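\documentclass[10pt,oneside]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\begin{center}
{\LARGE\textbf{Bi-Lipschitz equisingular approximation\\[1mm]
of holomorphic maps by Nash maps}}\vspace*{6mm}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We show that in Lempert's approximation theorem the Nash maps can be chosen so that
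the preimages of finitely many given subvarieties change only by a subanalytic bi-Lipschitz
homeomorphism close to the identity. Hence relatively compact domains in arbitrary Stein spaces
are bi-Lipschitz homeomorphic to domains in affine varieties, and every analytic set germ is
bi-Lipschitz equivalent to an algebraic one. The analogous assertion for function germs is false.
\vspace*{1mm}\\
\textbf{MSC (2020):} 32E30, 32S15, 32C07, 14P20, 13B40
\end{abstract}

\section{Introduction}
Artin's theorem \cite{A} approximates local analytic solutions of polynomial equations by
algebraic ones. Its global counterpart was obtained by Lempert \cite{Lem}, following the
nonsingular case in \cite{DLS}.

\begin{theorem}[Lempert]\label{lempert}
If $V$ and $W\subset\C^n$ are affine algebraic varieties and $K\subset W$ is compact and
holomorphically convex, then every holomorphic map $f:K\to V$ is a uniform limit of Nash maps
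$f_\nu:K\to V$.
\end{theorem}

Bilski and Parusi\'nski \cite{BP} found a geometric proof. They also showed
\cite[Theorem 5.1]{BP} that one can simultaneously approximate, as holomorphic chains, all
components of the pull-back of a finite branched covering. Neither result controls the
singularities of the approximating sets.

Such control has been available in two situations. If a reduced Stein space has \emph{isolated}
singularities, its relatively compact domains are biholomorphic to domains in affine varieties
\cite{Lem}. For arbitrary singularities the results are \emph{local and topological}. Mostowski
\cite{Mo1} proved that an analytic set germ is homeomorphic to an algebraic one, and Bilski,
Parusi\'nski and Rond \cite{BPR} extended this to function germs. The homeomorphism can be made
subanalytic and arc-analytic, with high order of tangency \cite{PP,BKPR}. One can also use
algebraic coefficients \cite{Ro} or preserve the Hilbert--Samuel function \cite{AP}. The
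introduction of \cite{BPR} asks whether the results of that paper hold with bi-Lipschitz
homeomorphisms.

Our main theorem is both global and bi-Lipschitz. We write $\|g\|=\sup|g|+\mathrm{Lip}(g)$.

\begin{theorem}\label{main}
Let $V,W,K,f$ be as in Theorem \ref{lempert}, and let $P_1,\dots,P_s$ be regular functions on
$W\times V$. There are neighborhoods $\Omega'\Subset\Omega$ of $K$ in $W$, Nash maps
$f_\nu:\Omega\to V$ converging uniformly to $f$, subanalytic homeomorphisms $h_\nu$ of $\C^n$,
and numbers $\eps_\nu\to0$, such that $\|h_\nu-\id\|\le\eps_\nu$, the set $h_\nu(\Omega')$ is
open in $\Omega$, and
$$\big|P_j\big(h_\nu(z),f_\nu(h_\nu(z))\big)-P_j(z,f(z))\big|\le\eps_\nu|P_j(z,f(z))|
\quad\text{for }z\in\Omega',\ j=1,\dots,s.$$
\end{theorem}

In particular, given finitely many subvarieties $Z_i\subset V$, the homeomorphism $h_\nu$ carries
each $f^{-1}(Z_i)$ onto $f_\nu^{-1}(Z_i)$ near $K$. To our knowledge this is new even for mere
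homeomorphisms. The theorem has a real version (Theorem \ref{general}), and we obtain the following
consequences. Throughout, $\K$ is $\R$ or $\C$.

\begin{corollary}\label{stein}
Every relatively compact open subset of a reduced Stein space is subanalytically bi-Lipschitz
homeomorphic to an open subset of an affine algebraic variety defined over $\Q(i)$. The zero set of
a real analytic function on $\R^n$, if compact, is carried onto a compact Nash subset of an open
ball by a subanalytic bi-Lipschitz homeomorphism of $\R^n$.
\end{corollary}

\begin{corollary}\label{germ}
Let $(X,0)\subset(\K^n,0)$ be an analytic set germ, $\eps>0$ and $e\geq2$. There is a subanalytic
homeomorphism germ $h$ of $(\K^n,0)$ such that $h(X)$ is the germ of an algebraic set, $h-\id$ is
$\eps$-Lipschitz, and $h(z)-z=O(|z|^e)$.
\end{corollary}

Thus the question of \cite{BPR} has a positive answer for sets. For functions the answer is
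negative (Proposition \ref{counter}), so the inequality in Theorem \ref{main} cannot be replaced
by the equality of the two values. Nor can $h_\nu$ be a diffeomorphism, by Whitney's example
(see \cite{Wh,BPR}). We do not claim that $h_\nu$ is arc-analytic. Unlike \cite{BP}, we use
N\'eron--Popescu desingularization.

Section \ref{outline} describes the proof and Section \ref{prelim} collects the tools. The proof
occupies Section \ref{proofs}. Section \ref{last} contains the corollaries, a generalization of
\cite[Theorem 5.1]{BP}, and the counterexample.

\section{Outline of the proof of Theorem \ref{main}}\label{outline}
We prove a more general statement, with extra variables $y$ on which the maps do not depend. A
\emph{polyhedron} is a compact subset of $\K^n$ given by finitely many inequalities
$|q_i(z)|\le c_i$ with $q_i\in\K[z]$. Points are polyhedra. For a polynomial $P(z,\xi,y)$ and a map
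$f$, put $P[f](z,y)=P(z,f(z),y)$.

\begin{theorem}\label{general}
Let $K\subset\K^n$ be a polyhedron, $L\subset\K^l$ a compact set, and $f:K\to\K^q$ an analytic
map. Let $k\subset\K$ be a dense subfield and $P_1,\dots,P_s\in k[z,\xi,y]$. There are
neighborhoods $U$ of $K$ and $\Omega\Subset U\times\K^l$ of $K\times L$, Nash maps
$f_\nu:U\to\K^q$ defined over $k$ and converging uniformly to $f$, subanalytic homeomorphisms
$h_\nu$ of $\K^{n+l}$, and numbers $\eps_\nu\to0$, such that $\|h_\nu-\id\|\le\eps_\nu$ and
\begin{equation}\label{ineq}
|P_j[f_\nu]\circ h_\nu-P_j[f]|\le\eps_\nu|P_j[f]|\quad\text{on }\Omega,\quad j=1,\dots,s.
\end{equation}
If $k=\K$, then for finitely many given points $a\in K$ and a given $e$, one can also have
$f_\nu-f=O(|z-a|^e)$ and, on $\Omega$, $h_\nu-\id=O(|z-a|^e)$.
\end{theorem}

As in \cite{Mo1,BPR}, we put $f$ in a family which preserves finitely many algebraic relations
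and contains Nash maps. In those papers the relations come from iterated discriminants of local
projections, a construction which is not available globally. We show instead, without
constructing the relations, that \emph{every} deformation of a germ which preserves sufficiently
many algebraic relations is bi-Lipschitz trivial.

The main step is to find Lipschitz vector fields (Proposition \ref{fields}). By a finiteness
principle of Fefferman and Shvartsman, it suffices to find them on sets with a bounded number of
points. In an ultrapower this becomes a linear problem over a valuation ring. Its solutions come
from differentiating Hahn series coefficientwise, which never decreases the valuation, and from
an induction on prime ideals (Lemma \ref{key}). Valued fields were used earlier in the theory of
Lipschitz stratifications by Halupczok and Yin \cite{HY}.

The flows of these fields need not be subanalytic. We correct them along a Lipschitz
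stratification (Lemma \ref{replace}). Finally, a second use of Popescu's theorem shows that the
local relations can all be imposed on one global family, and we patch the local trivializations.

\section{Preliminaries}\label{prelim}
\subsection{Lipschitz and subanalytic maps}\label{lip}
Subanalytic means globally subanalytic, that is, definable in the o-minimal structure
$\R_{\mathrm{an}}$ (see \cite{DM}). The closed ball of radius $\rho$ about $0$ is $\B_\rho$. We
use three standard facts.

(a) A Lipschitz map $g$ on a compact set extends to the whole space with norm at most $C\|g\|$,
where $C$ depends only on the dimension. The extension is subanalytic if $g$ is. (Use McShane's
formula in each coordinate and truncate.)

(b) If $\|g-\id\|\le\eta$ on $\B_\rho$ and $\eta$ is small, then $g$ is injective, it is open on
the interior, its image contains $\B_{\rho/2}$, and $\|g^{-1}-\id\|\le2\eta$. If the bound holds
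on the whole space, $g$ is a homeomorphism of that space.

(c) A continuous map on a subanalytic set is subanalytic if its graph lies in a subanalytic set
with finite fibers over the source. This follows from cell decomposition.

\begin{theorem}[{\cite[Theorem 1.1]{FS}}]\label{selection}
Assign to each point $\zeta$ of a metric space a nonempty compact convex set
$\Gamma(\zeta)\subset\R^r$. If $\Gamma$ has a $\lambda$-Lipschitz selection on every subset of at
most $2^r$ points, then it has a $\gamma\lambda$-Lipschitz selection, where $\gamma$ depends only
on $r$.
\end{theorem}

\subsection{Lipschitz stratifications}
A germ $X$ of a complex analytic set, or of a closed real semianalytic set, has a Lipschitz
stratification \cite{Mo2,Pa}. This is a filtration by closed sets $X_j$, complex analytic or
semianalytic respectively, such that each stratum $S_j=X_j\setminus X_{j-1}$ is empty or a manifold
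of dimension $j$ over $\K$, and the following holds \cite[Proposition 1.5]{Pa}. Call a vector field
\emph{stratified} if it is tangent to the strata. Then a stratified Lipschitz field $v$ on a set
$T$ with $X_{j-1}\subset T\subset X_j$ extends to a stratified field on $X$ of norm at most
$C\|v\|$.

We write $\Pi_x$ for the orthogonal projection onto the tangent space of the stratum through $x$.

\begin{lemma}\label{strat}
Let $Z_1,\dots,Z_s$ be smooth analytic hypersurfaces through $0\in\K^N$. A small ball has a
filtration $\{0\}=X_0\subset\dots\subset X_N$, with $X_N$ the whole ball and with sets and strata
of the above kind, such that:
\begin{enumerate}
\item[(i)] flows of stratified Lipschitz fields preserve every $S_j$ and every $Z_i$;
\item[(ii)] for $j\geq1$ there is a Lipschitz field $V_j$ of real matrices with stratified columns
such that $V_j=0$ on $X_{j-1}$ and $V_j(x)=\mathrm{dist}(x,X_{j-1})\Pi_x$ on $S_j$.
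\end{enumerate}
\end{lemma}
\begin{proof}
Take a Lipschitz stratification of the union $X_{N-1}$ of the $Z_i$ and the coordinate
hyperplanes. Stratified flows preserve strata by uniqueness of trajectories. A continuous
stratified field is tangent to each of these hypersurfaces on a dense subset, hence everywhere.
This gives (i). It also shows that all such fields vanish at $0$, so $\{0\}$ is a stratum by the
extension property.

Put $\delta=\mathrm{dist}(\cdot,X_{j-1})$. Let $x\in S_j$ and let $v$ be a unit tangent vector to
$S_j$ at $x$. Extending the field equal to $0$ on $X_{j-1}$ and to $\delta(x)v$ at $x$, we get
\begin{equation}\label{proj}
\delta(x)\,|\Pi_x-\Pi_{x'}|\le C|x-x'|\quad\text{for }x,x'\in S_j.
\end{equation}
So $\delta(x)\Pi_x$ is Lipschitz on $X_j$. Extend its columns to $X_{N-1}$ if $j<N$, and then to
the ball by \ref{lip}(a).
\end{proof}

Properties (i), (ii) and (\ref{proj}) pass to the products $X_j\times\K^d$, $Z_i\times\K^d$, with
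$V_j\oplus\delta\cdot\id$ in place of $V_j$.

\subsection{Rings of analytic functions}\label{rings}
Let $\cO(K)$ be the ring of germs of $\K$-analytic functions along $K$, and let $\cO_p$ be the
ring of germs at a point $p$. For a polyhedron $K\subset\K^n$ the ring $R=\cO(K)$ is noetherian
\cite{Fr}. Its maximal ideals correspond to the points of $K$, and its completions are power series
rings in $n$ variables. It is therefore regular, and it is excellent by
\cite[Theorem 102]{Ma1}. The homomorphisms
$$k[z]\to R,\qquad R[y]\to\cO_p\quad(p\in K\times\K^l)$$
are regular. Indeed, they become regular after the faithfully flat passage to the completion at
any point, and \cite[Theorem 32.1]{Ma2} applies.

\begin{theorem}[{Popescu \cite{Po}; see \cite[Tags 07GC, 07CI]{St}}]\label{popescu}
Let $R_1\to R_2$ be a regular homomorphism of noetherian rings. The inclusion of any finitely
generated $R_1$-subalgebra of $R_2$ factors through an $R_1$-algebra
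$R_1[u_1,\dots,u_d,v_1,\dots,v_r]/(G_1,\dots,G_r)$ in which $\det(\partial G/\partial v)$ is
invertible.
\end{theorem}

We also need the Jacobian criterion in $A=\K\{x\}$ \cite[\S30]{Ma2}. If $\fp$ is a prime of height
$c$, there are $s_1,\dots,s_c\in\fp$ which generate $\fp A_\fp$ and whose Jacobian matrix has rank
$c$ modulo $\fp$.

\subsection{Nash maps and deformations}\label{defo}
An analytic map is \emph{Nash} if its components are locally algebraic over the polynomials. We
say that a Nash map on $U\subset\K^n$ is \emph{defined over $k$} if it equals
$\varphi\circ\sigma$, where $\sigma$ is an analytic section over $U$ of an affine \'etale morphism
$M\to\mathbf{A}^n_k$ and $\varphi$ is a regular map on $M$ defined over $k$.

A \emph{deformation} of a subring $B\subset\cO_p$, $p\in\K^N$, is a ring homomorphism
$\Phi:B\to\cO_{(p,0)}$, into germs in $(x,w)\in\K^N\times\K^d$, such that $\Phi b(x,0)=b(x)$ for
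all $b\in B$. Here $d$ is arbitrary.

Let $F\subset B$ be finite. The family $(\Phi g)_{g\in F}$ is \emph{trivial at $p$} if there is a
closed ball $Q$ centered at $p$ with the following property. For every $\eps>0$ there are $\rho>0$
and a subanalytic Lipschitz map $r:Q\times\B_\rho\to\K^N$ such that, for all $w\in\B_\rho$,
$x\in Q$ and $g\in F$,
$$\|r(\cdot,w)-\id\|\le\eps\qquad\text{and}\qquad\Phi g(x,w)=0\iff g(r(x,w))=0.$$
The ball $Q$ does not depend on $\eps$.

\section{Proof of Theorem \ref{main}}\label{proofs}
\subsection{Reduction to smooth hypersurfaces}\label{reduction}
We first deduce Theorem \ref{main} from Theorem \ref{general}. The set $K$ is polynomially convex
in $\C^n$, so it lies in a polyhedron $K'$ such that $f$ is holomorphic near $K'\cap W$. Extend $f$
to $K'$ by Cartan's Theorem B. Apply Theorem \ref{general}, with $l=0$, to the $P_j$ together with
the equations of $W$ and of $V$. By (\ref{ineq}), for large $\nu$ and $z\in\Omega$, we have
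$h_\nu(z)\in W$ exactly when $z\in W$, and then $f_\nu(h_\nu(z))\in V$. The sets $h_\nu(\Omega)$
contain a fixed neighborhood of $K$, and Theorem \ref{main} follows.

Next, it suffices to prove Theorem \ref{general} when the $P_j[f]$ have nowhere vanishing
differentials, with (\ref{ineq}) replaced by
\begin{equation}\label{zeros}
P_j[f_\nu](h_\nu(x))=0\iff P_j[f](x)=0\qquad(x=(z,y)\in\Omega).
\end{equation}
We use the usual passage to graphs. Introduce variables $y'_1,\dots,y'_s$, and let $L'$ be a closed
ball about $0$ whose interior contains the values of $(P_j[f])_j$ on $K\times L$. Apply the weaker
statement to $L\times L'$ and to the polynomials $y'_j$ and $y'_j-P_j$. Let $\hat h_\nu$ be the
resulting homeomorphisms.

For $x$ near $K\times L$ put $\hat x=(x,(P_j[f](x))_j)$, and let $h_\nu(x)$ be the $x$-part of
$\hat h_\nu(\hat x)$. Let $\hat x^j$ be $\hat x$ with its $y'_j$-coordinate replaced by $0$. The
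$y'_j$-coordinate of $\hat h_\nu(\hat x)$ is $P_j[f_\nu](h_\nu(x))$, and that of
$\hat h_\nu(\hat x^j)$ is $0$. Hence
$$|P_j[f_\nu](h_\nu(x))-P_j[f](x)|\le\|\hat h_\nu-\id\|\,|\hat x-\hat x^j|
=\|\hat h_\nu-\id\|\,|P_j[f](x)|.$$
Also $\|h_\nu-\id\|\le C\|\hat h_\nu-\id\|$ on a fixed compact subanalytic neighborhood of
$K\times L$, and orders of vanishing are preserved. Extend $h_\nu-\id$ by \ref{lip}(a).

\subsection{Proof of Theorem \ref{general}}
The local input is the following result, proved in Section \ref{seclocal}.

\begin{proposition}\label{local}
Let $F\subset\cO_p$ be a finite set of germs with nonzero differentials at $p$. There is a finitely
generated $\Q$-algebra $B_p$, with $F\subset B_p\subset\cO_p$, such that for every deformation
$\Phi$ of $B_p$ the family $(\Phi g)_{g\in F}$ is trivial at $p$.
\end{proposition}

Put $R=\cO(K)$, $B_0=k[z,f]\subset R$ and $F=\{P_j[f]\}\subset B_0[y]$. We assume that the elements
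of $F$ have nonvanishing differentials, and we aim at (\ref{zeros}).

Let $B\subset R$ be a finitely generated $k[z]$-algebra containing $B_0$. A \emph{model} of $B$ is
a factorization $B\to E\stackrel{\iota}{\to}R$ given by Theorem \ref{popescu}, with
$E=k[z][u,v]/(G)$. Put $u_0=\iota(u)$. By the implicit function theorem there is a unique
$k[z]$-homomorphism $\Phi_E:E\to\cO(K\times\{0\})$, into functions of $(z,w)\in\K^n\times\K^d$,
which sends $u$ to $u_0+w$ and reduces to $\iota$ at $w=0$.

Uniqueness gives more. If $\Phi'$ is any $k[z]$-homomorphism from $E$ to analytic functions of
$(z,w')$ near $K\times\{0\}$ which reduces to $\iota$ at $w'=0$, then
\begin{equation}\label{univ}
\Phi'b(z,w')=\Phi_Eb(z,\lambda(z,w'))\quad(b\in E),\qquad\text{where }\lambda=\Phi'u-u_0.
\end{equation}
We apply $\Phi_E$ to $B[y]$ through $B\to E$, setting $\Phi_Ey=y$.

\medskip\noindent
\textit{Step 1. For each $p\in K\times L$ there is a model $E_p$ whose family
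$(\Phi_{E_p}g)_{g\in F}$ is trivial at $p$.}

Let $B_p$ be given by Proposition \ref{local}. Apply Theorem \ref{popescu} to the
$R[y]$-subalgebra of $\cO_p$ generated by $B_p$. We get maps $B_p\to S\to\cO_p$, where
$S=R[y][u',v']/(G')$, and the two maps $F\to B_p\to S$ and $F\to R[y]\to S$ agree.

The ring $S$ is the direct limit of the rings $S_B=B[y][u',v']/(G')$, where $B$ runs over the large
finitely generated $k[z]$-subalgebras of $R$. Since $B_p$ is finitely presented over $\Q$, we can
choose $B\supset B_0$ so that $\det(\partial G'/\partial v')$ is invertible in $S_B$, the map
$B_p\to S$ lifts to $S_B$, and the two maps on $F$ agree in $S_B$.

Let $E_p$ be a model of $B$. The map $\Phi_{E_p}:B[y]\to\cO_{(p,0)}$ extends to $S_B$: send $u'$
to its image in $\cO_p$ and solve $G'=0$ for $v'$. At $w=0$ the extension is the given map
$S_B\to\cO_p$. So it induces a deformation of $B_p$ which agrees with $\Phi_{E_p}$ on $F$, and
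Proposition \ref{local} applies.

\medskip\noindent
\textit{Step 2. There is one model whose family is trivial at every point of $K\times L$.}

Cover $K\times L$ by the interiors of finitely many of the balls $Q_p$ from Step 1. Let $E$ be a
model of the algebra generated by the images in $R$ of the corresponding $E_p$. Then $E_p$ maps to
$E$, and (\ref{univ}) gives $\Phi_Eg(x,w')=\Phi_{E_p}g(x,\lambda(z,w'))$ for $g\in F$, with
$\lambda(z,0)=0$.

Let $p'\in K\times L$ be interior to $Q_p$. On a small ball about $p'$ we have
$\|\lambda(\cdot,w')\|=O(|w'|)$. So the maps $r(x,\lambda(z,w'))$, restricted to small $w'$, show
triviality at $p'$. From now on $\Phi=\Phi_E$.

\medskip\noindent
\textit{Step 3. Nash maps.}

The set $K$ is polynomially convex in $\C^n$, also when $\K=\R$. By the Oka--Weil theorem there are
polynomial maps $u_\nu$, with coefficients in $k$, converging to $u_0$ on a fixed complex
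neighborhood of $K$. Put $\theta_\nu=u_\nu-u_0$. Then $\|\theta_\nu\|\to0$ on a fixed neighborhood
of $K$. If $k=\K$, a small polynomial correction makes $\theta_\nu$ vanish to order $e$ at the
given points. Define
$$f_\nu(z)=\Phi f(z,\theta_\nu(z)).$$
These maps converge to $f$. They are Nash and defined over $k$, because $E/(u-u_\nu)$ is \'etale
over $k[z]$. For $g=P_j[f]$ we have $P_j[f_\nu](x)=\Phi g(x,\theta_\nu(z))$.

\medskip\noindent
\textit{Step 4. Patching.}

Cover $K\times L$ by the interiors of small balls $Q_1,\dots,Q_t$ as in the definition of
triviality. Choose semialgebraic Lipschitz functions $\chi_i$, supported in these interiors, with
$\sum\chi_i=1$ near $K\times L$. Fix a small $\eps>0$ and corresponding maps $r_i$. For large $\nu$
put $\vartheta_i=(\chi_1+\dots+\chi_i)\theta_\nu$, with $\vartheta_0=0$, and define on $Q_i$
$$H_i(x)=r_i(x,\vartheta_i(x)),\qquad H'_i(x)=r_i(x,\vartheta_{i-1}(x)).$$
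For large $\nu$, both $H_i-\id$ and $H_i'-\id$ have norm at most $2\eps$. Extend them by composing
with the nearest-point retraction onto $Q_i$. Then $H_i$ and $H'_i$ are subanalytic homeomorphisms
of $\K^{n+l}$ which agree off $\mathrm{supp}\,\chi_i$.

Thus $\gamma_i=H_i^{-1}\circ H_i'$ is the identity off $\mathrm{supp}\,\chi_i$, and it maps this
support onto itself. For $g\in F$ we have
$$\Phi g(x,\vartheta_{i-1}(x))=0\iff\Phi g\big(\gamma_i(x),\vartheta_i(\gamma_i(x))\big)=0.$$
Off the support this is clear. On the support, both sides are equivalent to $g(H_i'(x))=0$.

Consequently $h_\nu=\gamma_t\circ\dots\circ\gamma_1$ satisfies (\ref{zeros}) on a fixed
neighborhood of $K\times L$. Also $\|h_\nu-\id\|\le C\eps$, with $C$ depending only on $t$. Now let
$\eps$ tend to $0$ slowly with $\nu$. Finally,
$|\gamma_i(x)-x|\le C\,\mathrm{Lip}(r_i)|\theta_\nu(z)|$, so $h_\nu-\id=O(|\theta_\nu|)$ for each
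$\nu$. This gives the last assertion of the theorem.\qed

\subsection{Proof of Proposition \ref{local}}\label{seclocal}
Take $p=0\in\K^N$. The next result is proved in Section \ref{secfields}.

\begin{proposition}\label{fields}
Let $F\subset\K\{x\}$ be any finite set. There is a finitely generated $\Q$-algebra $B$, with
$F\subset B\subset\K\{x\}$, with the following property. For every deformation $\Phi$ of $B$ and
every parameter $w_i$, there are a constant $C$ and a Lipschitz map $a^i(x,w)$ from a neighborhood
of $0$ to $\K^N$ such that
\begin{equation}\label{log}
|\partial_{w_i}\Phi g+a^i\cdot\partial_x\Phi g|\le C|\Phi g|\qquad(g\in F).
\end{equation}
\end{proposition}

The following lemma serves only to obtain subanalyticity.

\begin{lemma}\label{replace}
Let $(X_j)$ be the product with $\K^d$ of a filtration from Lemma \ref{strat}. For every small
$\rho>0$ there are $\rho',\eta_0,C>0$ with the following property. Let $\Psi$ be a map on $\B_\rho$
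with $\|\Psi-\id\|\le\eta\le\eta_0$. Suppose that $\Psi$ is subanalytic on $X_0\cap\B_\rho$, and
that $X_j\cap\B_\rho=\Psi^{-1}(Y_j)$ for some subanalytic sets $Y_j$. Then there is a map
$\kappa:\B_{\rho'}\to\B_\rho$ such that:
\begin{enumerate}
\item[(i)] $\|\kappa-\id\|\le C\eta$, and each point is joined to its image by finitely many
trajectories of stratified Lipschitz fields;
\item[(ii)] $\Psi\circ\kappa$ is subanalytic.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\Psi$ is subanalytic on $X_{j-1}$. We construct $\kappa$ on $\B_{\rho/2}$, satisfying
(i), so that $\Psi\circ\kappa$ is subanalytic on $X_j$. The map $\Psi\circ\kappa$ again satisfies
the hypotheses, so the lemma follows by induction. Constants do not depend on $\Psi$ or $\eta$.

Put $\delta=\mathrm{dist}(\cdot,X_{j-1})$ and $V=V_j$. Let $\beta$ be a subanalytic extension of
$(\Psi-\id)|_{X_{j-1}\cap\B_\rho}$ with $\|\beta\|\le C\eta$. Since $0\in X_{j-1}$, we have
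$|\Psi-\id-\beta|\le C_0\eta\delta$ on $\B_{\rho/2}$.

For a small vector $c$, let $\phi(\cdot,c)$ be the time-one map of the field $x\mapsto V(x)c$. We
have $|V|\le C\delta$. For $|c|,|c'|\le\tau$ with $\tau$ small, Gronwall's inequality gives
\begin{gather}
|\phi(x,c)-x|\le C\tau\delta(x),\qquad\mathrm{Lip}(\phi(\cdot,c)-\id)\le C\tau,\label{g1}\\
|\phi(x,c)-\phi(x,c')-V(x)(c-c')|\le C\tau\delta(x)|c-c'|.\label{g2}
\end{gather}
For $x\in S_j\cap\B_{\rho/2}$ and $|c|\le\tau:=2C_0\eta$, put
$$J(x,c)=\Psi(\phi(x,c))-x-\beta(x),\qquad T_x(c)=\Pi_x\big(c-J(x,c)/\delta(x)\big).$$
Recall that $V(x)=\delta(x)\Pi_x$. By (\ref{g2}), $T_x$ is $C\eta$-Lipschitz, hence
$\frac12$-Lipschitz if $\eta_0$ is small. Also $|T_x(0)|\le C_0\eta$. So $T_x$ has a fixed point
$c(x)$ with $|c(x)|\le\tau$. It is tangent to $S_j$ at $x$, and therefore
\begin{equation}\label{normal}
\Pi_xJ(x,c(x))=0.
\end{equation}

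By (\ref{g1}), $J(\cdot,c)$ is $C\eta$-Lipschitz and bounded by $C\eta\delta$. With (\ref{proj}),
this shows that $x\mapsto\delta(x)T_x(c)=V(x)c-\Pi_xJ(x,c)$ is $C\eta$-Lipschitz. Hence
$\delta(x)|T_x(c)-T_{x'}(c)|\le C\eta|x-x'|$, and the contraction property gives
\begin{equation}\label{cc}
\delta(x)|c(x)-c(x')|\le C\eta|x-x'|.
\end{equation}
Thus $b=\delta c$, extended by $0$ on $X_{j-1}\cap\B_\rho$, is $C\eta$-Lipschitz. Extend $b$ to
$\B_\rho$ by \ref{lip}(a), and put $c=b/\delta$ on $\B_{\rho/2}\setminus X_{j-1}$. Then
$|c|\le C\eta$ and (\ref{cc}) hold on this larger set. Define $\kappa(x)=\phi(x,c(x))$ there, and
$\kappa=\id$ on $X_{j-1}$. Property (i) follows from (\ref{g1}), (\ref{g2}) and (\ref{cc}).

By (\ref{normal}), the graph of $\Psi\circ\kappa$ over $S_j$ lies in the subanalytic set
$$\Gamma=\{(x,\zeta):x\in S_j\cap\B_{\rho/2},\ \zeta\in Y_j\setminus Y_{j-1},\
\Pi_x(\zeta-x-\beta(x))=0\}.$$
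We claim that $\Psi(\kappa(x))$ is isolated in the fiber $\Gamma_x$. Put $x_0=\kappa(x)\in S_j$. By
(\ref{proj}) and (\ref{g1}), $|\Pi_{x_0}-\Pi_x|\le C\eta$. So
$|\Pi_x(x'-x_0)|\geq\frac12|x'-x_0|$ for $x'\in S_j$ close to $x_0$. It follows that
$\Pi_x(\Psi(x')-\Psi(x_0))\ne0$ if $x'\neq x_0$. Since $\Psi$ is an open embedding near $x_0$ and
$\Psi^{-1}(Y_j\setminus Y_{j-1})=S_j\cap\B_\rho$, the claim follows.

The isolated points of the fibers of $\Gamma$ form a subanalytic set with finite fibers. So
$\Psi\circ\kappa$ is subanalytic on $S_j$ by \ref{lip}(c). On $X_{j-1}$ it equals $\Psi$.
\end{proof}

We now prove Proposition \ref{local}. Germs with $g(0)\ne0$ may be ignored. Apply Lemma
\ref{strat} to the hypersurfaces $g^{-1}(0)$, $g\in F$. Let $F'\supset F$ be a finite set of germs
such that each $X_j$ is described by the vanishing, and in the real case the signs, of elements of
$F'$. Let $B_p$ be the algebra given by Proposition \ref{fields} for $F'$, and let $\Phi$ be a
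deformation of it.

Let $\psi_w$ be the time-one map of the equation $\dot x=\sum_iw_ia^i(x,tw)$. On a fixed
neighborhood of $0$, Gronwall's inequality shows that $\psi_w(x)$ is Lipschitz in $(x,w)$ and that
$\|\psi_w-\id\|\le C|w|$. By (\ref{log}), the derivative of $\Phi g(x(t),tw)$ along a trajectory is
at most $C|w|\,|\Phi g(x(t),tw)|$ in modulus. Hence
\begin{equation}\label{mult}
|\Phi g(\psi_w(x),w)-g(x)|\le C|w|\,|g(x)|\qquad(g\in F').
\end{equation}

For small $\sigma>0$ put $\Psi(x,w)=(\psi_{\sigma w}(x),w)$. Then $\|\Psi-\id\|\le C\sigma$ on a
ball independent of $\sigma$. Define $Y_j$ by the conditions which define $X_j$, with
$\Phi g(x,\sigma w)$ in place of $g(x)$. By (\ref{mult}), $\Psi^{-1}(Y_j)=X_j\times\K^d$ on that
ball. On a smaller fixed ball, $\Psi(0,w)$ is the only point of $Y_0$ with second coordinate $w$.
So $\Psi$ is subanalytic on $X_0\times\K^d$ there.

Lemma \ref{replace} now gives a subanalytic map $\Theta=\Psi\circ\kappa$, defined on a ball
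independent of $\sigma$, with $\|\Theta-\id\|\le C\sigma$. By Lemma \ref{strat}(i) and
(\ref{mult}), the preimage of $\{\Phi g(x,\sigma w)=0\}$ under $\Theta$ is $\{g(x)=0\}$, for every
$g\in F$. Let $r(x,w)$ be the $x$-part of $\Theta^{-1}(x,w/\sigma)$. This subanalytic Lipschitz map
is defined for $x$ in a fixed ball and $w$ small. It satisfies the definition of triviality with
$\eps=C\sigma$.\qed

\subsection{Proof of Proposition \ref{fields}}\label{secfields}
Put $A=\K\{x_1,\dots,x_N\}$ and $\partial_i=\partial/\partial x_i$. Let $\fo$ be a valuation ring
containing $\Q$, possibly a field, with maximal ideal $\fm$. Given $d_{ij}\in\fo$ for
$1\le i,j\le m$, consider the ring
$$\Lambda=\{(a_1,\dots,a_m)\in\fo^m:\ a_i-a_j\in d_{ij}\fo\text{ for all }i,j\}.$$
It plays the role of the ring of Lipschitz functions on $m$ points. It is the kernel of a map
$\fo^m\to\bigoplus\fo/d_{ij}\fo$. Valuation rings are coherent and their extensions are flat. So
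$\Lambda$ is a finitely presented $\fo$-module, and its formation commutes with extensions of
$\fo$.

Let $\mu=(\mu_1,\dots,\mu_m):A\to\Lambda$ be a ring homomorphism, and let $B\supset F$ be a subring
of $A$. Derivations $D=(D_1,\dots,D_m):B\to\Lambda$ are taken with respect to $\mu$. Call $D$
\emph{logarithmic} if $D_jg\in\mu_j(g)\fo$ for all $j$ and all $g\in F$. Call $D$ \emph{tame} if it
is the sum of a logarithmic derivation and a $\Lambda$-linear combination of the
$\mu\circ\partial_i$. Both classes are $\Lambda$-modules, and membership depends only on the values
of $D$ on $F$.

\begin{lemma}\label{key}
There is a finitely generated $\Q$-algebra $B$, with $F\subset B\subset A$, such that every
derivation $B\to\Lambda$ is tame.
\end{lemma}
\begin{proof}
Put $\fp_j=\mu_j^{-1}(\fm)$. We use induction on $\sum_j(1+\mathrm{ht}\,\fp_j)$, for all
$(\fo,m,d_{ij},\mu)$ at once. Note that if $B$ works, so does any larger finitely generated
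algebra.

Suppose that $\{1,\dots,m\}$ splits into two nonempty parts such that $d_{ij}$ is a unit whenever
$i$ and $j$ lie in different parts. Then $\Lambda$ is a product, and we apply the induction
hypothesis to each factor. Otherwise all coordinates of an element of $\Lambda$ have the same
residue modulo $\fm$, and the element is invertible in $\Lambda$ if this residue is nonzero. In
particular all the $\fp_j$ equal one prime $\fp$, and $\mu(A\setminus\fp)$ consists of units.

Tameness means that the vector $(D_jg)\in\fo^{m\times F}$ lies in a certain submodule, whose
formation commutes with extensions of $\fo$. Hence it can be tested after a local extension of
valuation rings, which is faithfully flat. By Kaplansky's theorem \cite{Ka}, a valued field of
residue characteristic zero embeds in a Hahn series field $\mathbf{k}((T^\Gamma))$. So we may assume
that $\fo$ is the valuation ring of such a field.

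Choose $s_1,\dots,s_c\in\fp$ by the Jacobian criterion, numbering the variables so that
$\det(\partial_is_l)_{i,l\le c}\notin\fp$. Let $\pi\in\fm$ generate the ideal of $\fo$ generated by
all the $\mu_j(s_l)$. Then $\mu_j(\fp)\subset\pi\fo$. If $a,b\in\Lambda$ have all coordinates in
$\pi\fo$, the identity $a_ib_i-a_jb_j=a_i(b_i-b_j)+b_j(a_i-a_j)$ shows that $ab\in\pi\Lambda$.
Therefore
\begin{equation}\label{power}
\mu(\fp^{2e})\subset\pi^e\Lambda\qquad(e\geq1).
\end{equation}

\noindent
\textit{Step 1. There are a finitely generated $B_1\supset F$ and $e\geq1$ such that every
derivation $B_1\to\Lambda$ with values in $\pi^e\Lambda$ is tame.}

This is clear if $\pi=0$. Otherwise pass to the valuation ring $\fo[1/\pi]$. The new primes $\fp_j$
lie in $\fp$. At least one is strictly smaller, because some $\mu_j(s_l)$ becomes a unit. Let $B_1$
be given by the induction hypothesis for $\fo[1/\pi]$. Then every derivation $B_1\to\Lambda$ becomes
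tame after multiplication by a power of $\pi$.

These derivations form the kernel of a map between finite powers of $\Lambda$. By coherence they
form a finitely generated $\fo$-module, so one power $\pi^e$ suffices for all of them. Since
$\Lambda$ is torsion free, a derivation with values in $\pi^e\Lambda$ is $\pi^e$ times a
derivation. This proves Step 1.

\medskip\noindent
\textit{Step 2. There are $t_1,\dots,t_r\in A$, algebraically independent over $\Q$ modulo $\fp$,
and a finitely generated $B$ containing $B_1$, the $s_l$ and the $t_i$, with the following property.
Every derivation $D:B\to\Lambda$ which kills the $s_l$ and the $t_i$ satisfies
$D(B_1)\subset\pi^e\Lambda$.}

Choose $\mathcal{T}\subset A$ representing a transcendence basis over $\Q$ of the fraction field of
$A/\fp$. Let $M=\Omega_{A_\fp/\Q}$ be the module of K\"ahler differentials. Let $M'$ be the
submodule generated by the $ds_l$ and the $dt$, $t\in\mathcal{T}$. The conormal sequence gives
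$M=M'+\fp M$, and by iteration $M=M'+\fp^{2e}M$.

So for each of the finitely many generators $b$ of $B_1$ there is a relation in $\Omega_{A/\Q}$,
with finite sums,
$$q\,db=\sum\alpha_l\,ds_l+\sum\beta_i\,dt_i+\sum p_h\,db_h,
\qquad q\notin\fp,\quad t_i\in\mathcal{T},\quad p_h\in\fp^{2e}.$$
K\"ahler differentials commute with direct limits. Hence these relations hold in $\Omega_{B/\Q}$
for some finitely generated $B$. Apply $D$ to them, and use (\ref{power}) and the invertibility of
$\mu(q)$.

\medskip\noindent
\textit{Step 3. Every derivation $D:B\to\Lambda$ is tame.}

The residues $\bar t_i\in\mathbf{k}$ of the $\mu(t_i)$ are algebraically independent over $\Q$.
Choose derivations $\Delta_1,\dots,\Delta_r$ of $\mathbf{k}$ such that $(\Delta_i\bar t_l)$ is the
identity matrix. Let them act on Hahn series coefficientwise. They are derivations of $\fo$, and
$$\Delta_ia\in a\fo\qquad\text{for every }a\in\fo.$$
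Applied to differences of coordinates, this shows that $\Delta_i$ maps $\Lambda$ to itself. Applied
to the $\mu_j(g)$, it shows that $\Delta_i\circ\mu$ is logarithmic. Applied to the $\mu_j(s_l)$, it
shows that $\Delta_i\mu(s_l)$ has residue zero.

Consider the matrix of values of the tame derivations
$\Delta_1\mu,\dots,\Delta_r\mu,\mu\partial_1,\dots,\mu\partial_c$ on
$t_1,\dots,t_r,s_1,\dots,s_c$. Its residue is block triangular with invertible diagonal blocks, so
it is invertible over $\Lambda$. Hence there is a tame $D'$ such that $D-D'$ kills the $s_l$ and the
$t_i$. By Steps 1 and 2, $D-D'$ is tame, and so is $D$.
\end{proof}

Now suppose that Proposition \ref{fields} is false. Consider the directed set of pairs
$\alpha=(I,\nu)$, where $I\supset F$ is a finite subset of $A$ and $\nu\geq1$ is an integer. For
each $\alpha$ there is a deformation $\Phi_\alpha$ of $\Q[I]$ for which (\ref{log}), say with
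$i=1$, has no Lipschitz solution in any neighborhood of $0$.

This property survives the substitution of $\sigma w$ for $w$, where $\sigma>0$. Taking $\sigma$
small, we may assume that there is a ball $M_\alpha$ about $0$, of radius at most $1/\nu$, such that
\begin{equation}\label{small}
\|\Phi_\alpha b-b\|,\quad\|\partial_i(\Phi_\alpha b-b)\|,\quad\|\partial_{w_1}\Phi_\alpha b\|
\ \le\ 1/\nu\quad\text{on }M_\alpha\qquad(b\in I).
\end{equation}
For $\zeta\in M_\alpha$, let $\Gamma(\zeta)$ be the set of $a\in\K^N$ with $|a|\le\nu$ which
satisfy (\ref{log}) at $\zeta$ with $C=\nu$. This set is compact and convex, possibly empty. Put
$m=2^{2N}$. By Theorem \ref{selection} there are points
$\zeta_{\alpha,1},\dots,\zeta_{\alpha,m}\in M_\alpha$ on which $\Gamma$ has no $\nu$-Lipschitz
selection.

Choose an ultrafilter containing all the sets $\{\alpha\geq\alpha_0\}$. Let $\fo$ be the valuation
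ring of bounded elements in the corresponding ultrapower of $\K$. Let $d_{ij}\in\fo$ be the class
of $|\zeta_{\alpha,i}-\zeta_{\alpha,j}|$, and let $\eta\in\fm\setminus\{0\}$ be the class of
$1/\nu$. The elements of $\Lambda$ are precisely the classes of families of functions on the sets
$\{\zeta_{\alpha,j}\}_j$ with bounded norms.

By (\ref{small}), the values of $\Phi_\alpha b$ at these points define a homomorphism
$\mu:A\to\Lambda$. The values of $\partial_{w_1}\Phi_\alpha b$ and of $\partial_i\Phi_\alpha b$
define derivations $D$ and $\nabla_i$ from $A$ to $\Lambda$. Moreover,
$$\partial_i\Phi_\alpha b-\Phi_\alpha\partial_ib
=\partial_i(\Phi_\alpha b-b)-(\Phi_\alpha\partial_ib-\partial_ib)$$
has norm at most $2/\nu$ as soon as $b,\partial_ib\in I$. Hence
$\nabla_i=\mu\partial_i+\eta D^{(i)}$ for some derivations $D^{(i)}:A\to\Lambda$.

By Lemma \ref{key}, $D$ and the $D^{(i)}$ are tame. Modulo logarithmic derivations, the $\nabla_i$
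are thus obtained from the $\mu\partial_i$ by a matrix of the form $1+\eta H$ over $\Lambda$. Such a
matrix is invertible. It follows that $D+\sum a_i\nabla_i$ is logarithmic for some
$a\in\Lambda^N$.

Representatives of $a$ now solve (\ref{log}) on $\{\zeta_{\alpha,j}\}_j$ for almost all $\alpha$,
with norms and constants $C$ bounded independently of $\alpha$. Since $\nu\to\infty$ along the
ultrafilter, this contradicts the choice of the points. Proposition \ref{fields} is proved, and
with it Theorems \ref{general} and \ref{main}.\qed

\section{Consequences and sharpness of Theorem \ref{general}}\label{last}
\begin{proof}[Proof of Corollary \ref{stein}]
The closure of the given open set has a neighborhood which embeds as a closed analytic subset of a
polydisc. Near a smaller closed polydisc $K$, which contains the image of that closure, the subset
is the zero set of a holomorphic map $f$. Apply Theorem \ref{general} with $k=\Q(i)$, $l=0$ and
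$P_j=\xi_j$. For large $\nu$, $h_\nu$ maps our set onto an open subset of $f_\nu^{-1}(0)$. Write
$f_\nu=\varphi\circ\sigma$ as in Section \ref{defo}. Then $\sigma$ maps $f_\nu^{-1}(0)$
biholomorphically onto an open subset of the affine variety $\varphi^{-1}(0)$.

In the real case, let $K$ be a ball containing the zero set in its interior.
\end{proof}

\begin{proof}[Proof of Corollary \ref{germ}]
Write $X=f^{-1}(0)$, and apply Theorem \ref{general} with $K=\{0\}$ and $k=\K$. For large $\nu$,
$h_\nu(X)$ is a Nash germ, $h_\nu-\id$ is $\eps/2$-Lipschitz, and $h_\nu(z)-z=O(|z|^e)$. By
\cite[Theorem 2]{BK}, there is a Nash diffeomorphism germ $\sigma$ of $(\K^n,0)$ which carries
$h_\nu(X)$ onto the germ of an algebraic set $Y$. Let $\tau$ be the Taylor polynomial of $\sigma$
of degree $e$. Then $h=\tau^{-1}\circ\sigma\circ h_\nu$ carries $X$ onto the germ of the algebraic
set $\tau^{-1}(Y)$. It has the required properties on a small ball.
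\end{proof}

The extra variables $y$ give a generalization of \cite[Theorem 5.1]{BP}. It needs no assumption on
dimension, properness or the discriminant. For an algebraic set $V\subset\C^q\times\C^l$ and a map
$f$ to $\C^q$, put $\mathcal{V}(f)=(f\times\id)^{-1}(V)$.

\begin{corollary}\label{pull}
Let $U\subset\C^n$ be a Runge domain and $f:U\to\C^q$ a holomorphic map. Let $U_0\Subset U$ and
$\Omega\Subset U_0\times\C^l$ be open. There are Nash maps $f_\nu:U_0\to\C^q$ converging uniformly
to $f$, and subanalytic homeomorphisms $h_\nu$ with $\|h_\nu-\id\|\to0$, such that
$h_\nu(\mathcal{V}(f)\cap\Omega)=\mathcal{V}(f_\nu)\cap h_\nu(\Omega)$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{general} to the equations of $V$, a polyhedron $K$ with
$U_0\subset K\subset U$, and a large ball $L$.
\end{proof}

The maps $h_\nu$ match the irreducible components of the two sets. Indeed, they preserve Hausdorff
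dimension, and a closed set of real codimension two does not disconnect a manifold. If $M$ is a
pure-dimensional union of components, then $h_\nu(M)$ is therefore a Nash set, and near a regular
point of $M$ it is a one-sheeted graph over $M$. So $h_\nu(M)\to M$ in the sense of chains, which is
the conclusion of \cite[Theorem 5.1]{BP}.

Finally, we show that (\ref{ineq}) cannot be improved to $P_j[f_\nu]\circ h_\nu=P_j[f]$. The idea
of comparing values on polar curves is due to Henry and Parusi\'nski \cite{HP}. We combine it with a
transcendental modulus, as in \cite{Wh}.

\begin{proposition}\label{counter}
The germ at $0\in\K^3$ of
$$f(x,y,t)=x^4-\tfrac43(1+t)x^3y^2+2tx^2y^4+e^ty^8$$
is not of the form $g\circ h$ with $g$ a Nash germ and $h$ a bi-Lipschitz homeomorphism germ.
\end{proposition}
\begin{proof}
We have $f_x=4x(x-y^2)(x-ty^2)$. On the surfaces $x=0$, $x=y^2$ and $x=ty^2$, the function $f$
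equals $c_i(t)y^8$, where respectively
$$c_0=e^t,\qquad c_1=e^t+\tfrac13(2t-1),\qquad c_2=e^t+\tfrac13t^3(2-t).$$
None of these vanishes near $t=0$.

For a function $g$, a small ball $U$ about $0$ and a constant $C$, let $\Sigma(g,U,C)\subset\K^2$ be
the set of limits of $(g(p_1)/g(p_0),g(p_2)/g(p_0))$ along sequences of triples in $U$ with
$$0\ne g(p_0)\to0,\qquad|\nabla g(p_i)|\le C|g(p_0)|^{7/8},\qquad|p_i-p_0|\le C|g(p_0)|^{1/4}.$$
If $g$ is Nash, this set is semialgebraic.

Consider such a sequence for $f$, with $p_i=(x_i,y_i,t_i)$, and put $\rho=|x_0|^{1/2}+|y_0|$. Since
$f=f_x=0$ only on the $t$-axis, $\rho\to0$. From $f(p_0)=O(\rho^8)$ we get $f_x(p_i)=O(\rho^7)$ and
$p_i-p_0=O(\rho^2)$. Hence $x_i=\xi_iy_i^2+O(\rho^{7/3})$ with $\xi_i\in\{0,1,t_i\}$. It follows
that $\rho=O(|y_0|)$ and $y_i/y_0\to1$. So $\Sigma(f,U,C)$ lies in the union of the finitely many
curves $t\mapsto(c_j/c_i,c_l/c_i)$, and it has empty interior.

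Conversely, take three points with the same $y$ and $t$, one on each of the three surfaces. They
show that, for large $C$, the set $\Sigma(f,U,C)$ contains $\gamma(t)=(c_1/c_0,c_2/c_0)$ for all
small $t$.

Suppose that $f=g\circ h$. Then $|\nabla f|$ and $|\nabla g|\circ h$ are comparable, so
$$\Sigma(f,U_1,C_1)\subset\Sigma(g,U_2,C_2)\subset\Sigma(f,U_3,C_3)$$
for suitable balls and constants, with $C_1$ large. Thus $\gamma(t)$ lies, for small $t$, in a
semialgebraic set with empty interior. Hence it satisfies a nontrivial real polynomial equation.

But $(\gamma_2-1)/(\gamma_1-1)$ is a nonconstant rational function of $t$, and
$\gamma_1-1=\frac13(2t-1)e^{-t}$. So $\gamma_1$ and $\gamma_2$ are algebraically independent. For
$\K=\R$ this is a contradiction. For $\K=\C$, treating $t$ and $\bar t$ as independent variables
shows that $\gamma_1,\gamma_2,\bar\gamma_1,\bar\gamma_2$ are algebraically independent, which is
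again a contradiction.
\end{proof}

\end{document}
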